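\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\newcommand{\Hess}{\mathop{\rm Hess}\nolimits}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}
\title{Inverse boundary value problems for plates and elastic bodies with non-smooth moduli and local data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that both leading coefficients of the isotropic plate operator, and both moduli of the Lam\'e system, are determined by measurements on an arbitrarily small piece of the boundary. This holds in every dimension $d\geq2$. The shear modulus is assumed to have two bounded derivatives, while the other modulus need only be bounded and measurable. The proof continues a mixed Green kernel up to the diagonal and shows that the order of its singularity cannot increase along the diagonal.
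\end{abstract}

\section{Introduction}

This paper concerns the recovery of the leading coefficients in the two basic operators of isotropic linear elasticity. Let $\Omega\subset\R^d$, $d\geq2$, be bounded, open and connected, and let $e(u)$ be the symmetric gradient of a vector field $u$. The operators are the Lam\'e system
\begin{equation}\label{eq:lame}
Lw=-\div(2\mu\,e(w))-\nabla(\lambda\div w),
\end{equation}
which acts on vector fields, and the plate operator
\begin{equation}\label{eq:plate}
Lw=\div\div(2\mu\nabla^2w)+\Delta(\lambda\Delta w),
\end{equation}
which acts on scalars. We denote the order by $2m$, so that $m=1$ in \eqref{eq:lame} and $m=2$ in \eqref{eq:plate}. The principal part of \eqref{eq:plate} is $(\lambda+2\mu)\Delta^2$. When $d=2$ it describes a Kirchhoff--Love plate with bending stiffness $\lambda+2\mu$. A pair of real coefficients is called {\em admissible} if, for some $c_0>0$,
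\begin{equation}\label{eq:adm}
\lambda\in L^\infty(\Omega),\qquad \mu\in W^{2,\infty}(\Omega),\qquad \mu\geq c_0,\qquad 2\mu+d\lambda\geq c_0 .
\end{equation}

Let $\cO$ be a ball such that $\Omega\cap\cO$ is the part of $\cO$ on one side of a smooth hypersurface through its center, and put $\Gamma=\p\Omega\cap\cO$. Nothing is assumed about the rest of the boundary. For $f\in C_0^\infty(\cO)$ we solve the Dirichlet problem
\begin{equation}\label{eq:dirichlet}
Lw_f=0\ \text{ in }\Omega,\qquad w_f-f\in H^m_0(\Omega).
\end{equation}
The {\em local Dirichlet to Neumann map} is the form $\Lambda(f,f')=\cB(w_f,f')$ on $C_0^\infty(\cO)$, where $\cB$ is the elastic energy form \eqref{eq:form}. It records the forces and moments on $\Gamma$ which are needed to produce a given displacement of $\Gamma$. We ask whether $\Lambda$ determines $\lambda$ and $\mu$.

The model for such questions is Calder\'on's conductivity problem \cite{Cal}. Uniqueness for smooth conductivities in dimensions $d\geq3$ is due to Sylvester and Uhlmann \cite{SU}. The smoothness was lowered to one derivative by Haberman and Tataru \cite{HT} and Caro and Rogers \cite{CR}, and further by Chen, Jiang, Liu and Tao \cite{CJLT}. Two recent preprints of OpenAI show that uniqueness fails for bounded measurable conductivities in three dimensions \cite{OAI1}, and that a smooth Riemannian metric is determined by data on one boundary patch when $d\geq 3$ \cite{OAI2}.

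For polyharmonic operators, Krupchyk, Lassas and Uhlmann \cite{KLU} recovered first order perturbations. Assylbekov and Iyer \cite{AI} and Brown and Gauthier \cite{BG} allowed these perturbations to be distributions, and Brown, Gauthier and Faraco \cite{BGF} treated non-smooth terms of higher order. In these papers the leading part is known. In elasticity, which is the main reason for studying the biharmonic operator, the unknown material is in the leading part. Indeed, the energy of \eqref{eq:plate} is the sum of the two forms used for $\Delta^2$ in \cite{BG}, each with an unknown weight.

The inverse problems for \eqref{eq:lame} and \eqref{eq:plate} go back to Ikehata \cite{Ik1,Ik2}. For the Lam\'e system with data on the whole boundary, Nakamura and Uhlmann \cite{NU} and Eskin and Ralston \cite{ER} proved uniqueness for smooth moduli with $\mu$ close to a constant. The restriction on $\mu$ was removed in the plane by Imanuvilov and Yamamoto \cite{IY}. In three dimensions it was removed only this year, again for smooth moduli, by OpenAI \cite{OAI3} and by Diao and Durdiev \cite{DD}. The results we know for local data require special structure. The shear modulus is constant in \cite{IUY}, both moduli are piecewise constant in \cite{BFV}, and symmetry or quasianalyticity is assumed in \cite{CJLT2}. Our main result needs no structure, no smallness and no continuity of $\lambda$.

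\begin{theorem}\label{th:main}
Let $d\geq2$ and let $\Omega$ and $\Gamma$ be as above. Let $L_1$ and $L_2$ be two Lam\'e systems \eqref{eq:lame}, or two plate operators \eqref{eq:plate}, with admissible coefficients $(\lambda_1,\mu_1)$ and $(\lambda_2,\mu_2)$. If their local Dirichlet to Neumann maps on $\Gamma$ agree, then $\mu_1=\mu_2$ and $\lambda_1=\lambda_2$ almost everywhere in $\Omega$.
\end{theorem}

We do not claim that the hypothesis on $\mu$ is optimal. Unique continuation for \eqref{eq:lame} holds when $\mu$ is Lipschitz \cite{LNUW}, and our argument does not reach that class.

The proof does not use complex geometrical optics solutions in the interior. From \cite{OAI2} we take the idea of a mixed Green kernel $K(x,y)$, which solves one equation in $x$ and the other in $y$. We also take from there the ideas of continuing $K$ toward the diagonal and of using its flux to transfer solutions from one equation to the other. That paper treats smooth scalar equations of second order, and we prove what we need from the beginning.

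The new ingredient is Theorem \ref{th:diag}. It concerns any vector valued kernel which is harmonic in each variable up to first order terms with bounded coefficients. If such a kernel is $O(|x-y|^{1-d})$ near one point of the diagonal, then it is so near every point. The theorem applies to the kernel formed from the displacement and the pressure, and it forces the transfer of solutions to be the identity.

Section \ref{sec:notation} fixes notation. In Section \ref{sec:carleman} we prove a Carleman estimate and construct the mixed kernel. Section \ref{sec:diag} contains the estimate near the diagonal. In Section \ref{sec:forms} we pass from boundary data to Green operators, and Section \ref{sec:main} gives the proof of uniqueness. Two facts about the Laplacian are placed in an appendix.

\section{Notation}\label{sec:notation}

We write $H^k=W^{k,2}$, and $E$ for the fundamental solution of $-\Delta$. The notation $a\lesssim b$ means $a\leq Cb$, where $C$ may depend on the coefficients and on fixed sets and cutoffs, but not on the parameters $\tau$, $s$, $r$.

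To treat the two operators together, we associate to $w$ the vector field $u=w$ if $m=1$, and $u=\nabla w$ if $m=2$. Then $L$ is defined weakly by the symmetric form
\begin{equation}\label{eq:form}
\cB(w,w')=\int_\Omega 2\mu\,e(u):e(u')+\lambda\div u\,\div u'\,dx .
\end{equation}
By \eqref{eq:adm} and Korn's first inequality, $\cB$ is coercive on $H^m_0(\Omega)$. The inverse of $L$ is the Green operator $G:H^{-m}(\Omega)\to H^m_0(\Omega)$. A {\em solution} is a function $w\in H^m_{loc}$ with $Lw=0$. Solutions satisfy the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\sum_{j\leq m}r^j\|\nabla^jw\|_{L^2(B(x,r))}\lesssim\|w\|_{L^2(B(x,2r))}.
\end{equation}

A vector valued function $U\in L^2_{loc}$ is {\em almost harmonic}, with constant $A$, if
\begin{equation}\label{eq:almost}
\Delta U=\div F+F_0,\qquad |F|+|F_0|\leq A|U| .
\end{equation}
The interior $L^p$ estimates for $\Delta$ show that $U\in W^{1,p}_{loc}$ for all $p<\infty$, so $U\in C^{3/4}_{loc}$. They also show that, for $r\leq1$, the supremum of $|U|$ on $B(x,r)$ is bounded by a constant times its quadratic mean on $B(x,2r)$. Finally, Green's formula for a ball $B$ of radius $r\leq 1$ gives
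\begin{equation}\label{eq:poisson}
\sup_B|U-H|\lesssim r\sup_B|U|,
\end{equation}
where $H$ is the Poisson integral of $U|_{\p B}$.

We will make two uses of the metrics
\begin{equation}\label{eq:metric}
g=\ell^{-2}dx^2,\qquad \ell(x)=e^{-s(|x|^2-b)},\qquad s\geq1,\quad 0<b\leq 1,
\end{equation}
on $\R^d$. The sectional curvature of a plane $\Pi$ is $-\ell^2(4s+4s^2|x^\perp|^2)$, where $x^\perp$ is the component of $x$ normal to $\Pi$. Thus $g$ is complete and negatively curved, and its distance function $\rho(x,y)$ is smooth for $x\neq y$. Let $\gamma$ be the unit speed geodesic from $x$ to $y$, and let $\Xi=(\Xi_1,\Xi_2)$ be a tangent vector at $(x,y)$. The second variation formula reads
\begin{equation}\label{eq:index}
\Hess\rho(\Xi,\Xi)=\int_0^\rho|J'|^2-\langle R(J,\gamma')\gamma',J\rangle\,dt .
\end{equation}
Here $J$ is the normal Jacobi field whose end values are the components $\Xi_1^\perp$, $\Xi_2^\perp$ normal to $\gamma$.

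\section{Carleman estimates and the mixed Green kernel}\label{sec:carleman}

We start by reducing both equations to \eqref{eq:almost}. The use of the displacement together with a pressure is familiar from the study of unique continuation, see \cite{LNUW}. The {\em lift} of $w$ is
\begin{equation}\label{eq:lift}
U=(u,P),\qquad P=(\lambda+2\mu)\div u+2u\cdot\nabla\mu .
\end{equation}
Since $\lambda+2\mu$ is bounded below, we have $|\div u|\lesssim|U|$.

\begin{lemma}\label{lm:lift}
If $w\in H^m_{loc}$, then $\Delta U=\div F+F_0+f$ with $|F|+|F_0|\lesssim|U|$. Here $f=(-\mu^{-1}Lw,-\div Lw)$ if $m=1$, and $f=(0,Lw)$ if $m=2$. In particular, lifts of solutions are almost harmonic.
\end{lemma}

\begin{proof}
Let $S=(\nabla^2\mu)u+(\div u)\nabla\mu$, so that $|S|\lesssim|U|$. We sum over repeated indices. From $\p_j(\mu\p_iu_j)=\p_i\div(\mu u)-S_i$ we get
\begin{equation}\label{eq:reduce}
\p_j(2\mu e_{ij}(u))+\p_i(\lambda\div u)=\p_j\big(\mu(\p_ju_i-\p_iu_j)\big)+\p_iP-2S_i .
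\end{equation}
The first term on the right is divergence free. Thus the divergence of \eqref{eq:reduce} is the required equation for $P$, for both values of $m$.

If $m=2$, the equation for $u$ is $\Delta u=\nabla\div u$. If $m=1$, we divide \eqref{eq:reduce} by $\mu$ and obtain
\[
\Delta u_i=\p_i\div u-(\p_ju_i-\p_iu_j)\p_j\log\mu-\mu^{-1}\big(\p_iP-2S_i+(Lw)_i\big).
\]
The factors $\nabla\log\mu$ and $\mu^{-1}$ are Lipschitz, so they may be moved under the derivatives.
\end{proof}

A smooth real function $\psi$ is a {\em Carleman weight} on a compact set if, at each point of the set, $\nabla\psi\neq0$ and $\nabla^2\psi$ has positive trace on every two-dimensional plane containing $\nabla\psi$. An example is $|x|^{-2}$. The condition may be checked with the Hessian of any conformal metric $e^{2\phi}dx^2$. Indeed, the two Hessians differ by $d\phi\otimes d\psi+d\psi\otimes d\phi-(\nabla\phi\cdot\nabla\psi)I$, which has trace zero on these planes.

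\begin{proposition}\label{prop:carleman}
Let $\psi$ be a Carleman weight on a compact subset of $\Omega$. For large $\tau$ and all $w\in H^m$ supported in this set,
\[
\|e^{\tau\psi}w\|_{H^m(\R^d)}\lesssim\tau^C\|e^{\tau\psi}Lw\|_{H^{-m}(\R^d)} .
\]
\end{proposition}

\begin{proof}
Proposition \ref{prop:shift} and Lemma \ref{lm:lift} give
\[
\|e^{\tau\psi}U\|_{L^2}\lesssim\tau^{-1/2}\|e^{\tau\psi}U\|_{L^2}+\tau^{1/2}\|e^{\tau\psi}Lw\|_{H^{-m}},
\]
and we absorb the first term on the right. The equation for $u$ then bounds $\Delta(e^{\tau\psi}u)$ in $H^{-1}$, and so $e^{\tau\psi}u$ in $H^1$, with the loss of a power of $\tau$. When $m=2$ we also use $\tau\|e^{\tau\psi}w\|_{L^2}\lesssim\|e^{\tau\psi}\nabla w\|_{L^2}$, which follows by integrating $\div(e^{2\tau\psi}w^2\nabla\psi)$.
\end{proof}

\begin{corollary}\label{cor:three}
Let $D\subset\Omega$ be open and connected, let $D_0\subset D$ be a ball and let $D_1\Subset D$. There is $\theta\in(0,1)$ so that solutions in $D$ satisfy
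\begin{equation}\label{eq:three}
\|w\|_{L^2(D_1)}\lesssim\|w\|_{L^2(D_0)}^\theta\|w\|_{L^2(D)}^{1-\theta}.
\end{equation}
If $D_0$, $D_1$ and $D$ are concentric balls of radii $R$, $(1+\epsilon)R$ and $4R$, then $\theta$ may be taken as close to $1$ as we wish by taking $\epsilon$ small.
\end{corollary}

\begin{proof}
Consider balls centered at the origin. We apply Proposition \ref{prop:carleman} with $\psi=R^2|x|^{-2}$ to $\chi w$. The cutoff $\chi$ is supported in $(1-\epsilon)R\leq|x|\leq3R$ and equals one for $(1-\epsilon/2)R\leq|x|\leq2R$. With \eqref{eq:cacc} this gives, for small $\epsilon$,
\[
\|w\|_{L^2(D_1)}\lesssim e^{8\epsilon\tau}\|w\|_{L^2(D_0)}+e^{-\tau/2}\|w\|_{L^2(D)} .
\]
Optimizing in $\tau$ proves the second assertion. The first follows by using a chain of balls.
\end{proof}

Now let $L_1$ and $L_2$ be two operators of the same type. A {\em double solution} on an open subset of $\Omega\times\Omega$ is a continuous function $K(x,y)$ which is an $L_2$-solution in $x$ for each $y$, and an $L_1$-solution in $y$ for each $x$. When $m=1$, $K=(K_{ij})$ is a matrix, with $L_2$ acting on the first index and $L_1$ on the second.

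On a product of small balls, a double solution is an element of the Hilbert tensor product of the two spaces of $L^2$ solutions. Thus interior estimates may be used in each variable. It follows that double solutions lie locally in $H^m\otimes H^m$ and are preserved by local $L^2$ limits. If we apply the lift for $L_2$ in $x$ and the lift for $L_1$ in $y$, we obtain a continuous function $\bK$ which is almost harmonic in each variable. By Corollary \ref{cor:three}, a double solution on a connected set which vanishes on an open subset vanishes identically.

The same estimates show that, off the diagonal, the Green operator $G_j$ has a kernel $G_j(x,y)$ which is a double solution for the pair $(L_j,L_j)$.

Our next lemma is an analog of the Hartogs extension theorem.

\begin{lemma}\label{lm:hartogs}
Let $\psi_1$, $\psi_2$ be Carleman weights near $x_0$, $y_0$ which vanish at these points, and put $\psi(x,y)=\psi_1(x)+\psi_2(y)$. A double solution which is defined near $(x_0,y_0)$ on the side $\psi>0$ extends as a double solution to a full neighborhood of $(x_0,y_0)$.
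\end{lemma}

\begin{proof}
Call the double solution $K$. Choose $\epsilon$ and $\delta$ so small that $\theta_1=\psi_1-\epsilon|x-x_0|^2$ and $\theta_2=\psi_2-\epsilon|y-y_0|^2$ are Carleman weights on the closed balls of radius $4\delta$ about $x_0$ and $y_0$. We also require the product of these balls to lie in the given neighborhood. Put $\theta=\theta_1+\theta_2$ and $a=\epsilon\delta^2/4$.

Let $V\subset B(x_0,\delta)\times B(y_0,\delta)$ be a neighborhood of $(x_0,y_0)$ on which $\theta>-a$ and for which $V\cap\{\psi>0\}$ is connected. Choose $a'\in(0,a)$ so that $\theta>2a'$ somewhere in $V$. Let $F=\eta(\psi)K$, where $\eta$ is smooth, $\eta=0$ below $a'/2$ and $\eta=1$ above $a'$.

Let $X=H^m(B(x_0,4\delta))$, and let $X^0$ be its subspace of functions supported in $\bar B(x_0,2\delta)$. Let $Y$ be the space of elements of $H^{-m}(\R^d)$ supported in $\bar B(x_0,3\delta)$. The {\em $\tau$-norm} in these spaces is the usual norm after multiplication by $e^{\tau\theta_1}$. The $\tau$-norms and the $(\tau+1)$-norms are uniformly equivalent.

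Put $\cL_x=\chi L_2:X\to Y$, where $\chi\in C_0^\infty(B(x_0,3\delta))$ is one near $\bar B(x_0,2\delta)$. By Proposition \ref{prop:carleman}, the restriction of $\cL_x$ to $X^0$ has a left inverse $R_x^\tau:Y\to X^0$. The operator $\Pi_x^\tau=I-R_x^\tau\cL_x$ vanishes on $X^0$. The operators $\cL_x$, $R_x^\tau$ and $\Pi^\tau_x$ are all $O(\tau^C)$ in the $\tau$-norms. We define $\cL_y$, $R_y^\tau$ and $\Pi_y^\tau$ in the same way from $L_1$ and $\theta_2$, and we work in the tensor products of these spaces.

The distributions $\cL_xF$ and $\cL_yF$ are supported where $\psi\leq a'$, so their $\tau$-norms are $O(\tau^Ce^{a'\tau})$. In $\Pi_y^\tau\cL_xF$ we may first multiply $\cL_xF$ by a smooth function of $y$ which vanishes on $B(y_0,\delta)$ and is one outside $B(y_0,2\delta)$. On the support of this product, $\theta\leq a'-4a\leq-3a$. Hence $\Pi_y^\tau\cL_xF$, and likewise $\Pi_x^\tau\cL_yF$, has $\tau$-norm $O(e^{-2a\tau})$.

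The functions $F_\tau=\Pi_x^\tau\Pi_y^\tau F$ satisfy
\begin{align*}
F_{\tau+1}-F_\tau&=(R_x^\tau-R_x^{\tau+1})\Pi_y^{\tau+1}\cL_xF+(R_y^\tau-R_y^{\tau+1})\Pi_x^\tau\cL_yF,\\
\cL_xF_\tau&=(I-\cL_xR_x^\tau)\Pi_y^\tau\cL_xF,\qquad \cL_yF_\tau=(I-\cL_yR_y^\tau)\Pi_x^\tau\cL_yF,\\
F-F_\tau&=R_x^\tau\Pi_y^\tau\cL_xF+R_y^\tau\cL_yF .
\end{align*}
Let $\tau\to\infty$ through the integers. The first line shows that $F_\tau$ converges locally in $H^m\otimes H^m$ on $V$, and the second that the limit is a double solution. The third shows that the limit equals $K$ where $\theta>2a'$. By unique continuation it equals $K$ on $V\cap\{\psi>0\}$.
\end{proof}

We can now construct the mixed kernel.

\begin{theorem}\label{th:mixed}
Suppose that $\bar B(0,4)\subset\Omega$ and that the coefficients of $L_1$ and $L_2$ agree on $B(0,1)$. Suppose also that $G_1f=G_2f$ on $B(0,1)$ for all $f\in L^2(B(0,1))$. Then there is a shell $D=\{1/3<|x|<R\}$ with $R>1$ and a double solution $K$ on $\{(x,y)\in D\times D:x\neq y\}$ such that $K=G_1$ when $|x|<1$.
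\end{theorem}

\begin{proof}
For $x\neq y$, put $K=G_1$ if $|x|<1$ and $K=G_2$ if $|y|<1$. By our hypotheses this is a well defined double solution. We extend it in three steps.

{\em Step 1. There is $c\in(0,1/4)$ such that $K$ extends to $\{|x|<1+c,\ |y|>3/2\}$ and to $\{|x|>3/2,\ |y|<1+c\}$.}

We use quantitative Runge approximation, as in R\"uland and Salo \cite{RS}. Let $|p|=1$, $B=B(p,1/10)$ and $B_0=B(0,1/4)$. Let $w$ be an $L_1$-solution on $3B$ with $L^2$ norm one. Let $\eta\in C_0^\infty(2B)$ be one on $\frac32B$. For $\varphi\in L^2(B)$ and $z=G_1\varphi$, we apply \eqref{eq:cacc} and then \eqref{eq:three} in $\Omega\setminus\bar B$ to get
\[
|\langle w,\varphi\rangle|=|\langle L_1(\eta w),z\rangle|\lesssim e^{Cn}\|z\|_{L^2(B_0)}+e^{-n}\|\varphi\|_{L^2(B)},\qquad n\geq1 .
\]
By the Hahn--Banach theorem, there are $f_n\in L^2(B_0)$ with $\|f_n\|_{L^2}\lesssim e^{Cn}$ and $\|w-G_1f_n\|_{L^2(B)}\lesssim e^{-n}$.

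The function $G_2(f_{n+1}-f_n)$ is $O(e^{Cn})$ in $L^2(\Omega)$. On $B(19p/20,1/20)$ it equals $G_1(f_{n+1}-f_n)$, and so it is $O(e^{-n})$ there. By the second part of Corollary \ref{cor:three}, it is $O(e^{-n/2})$ on $B(p,3c)$ for some $c>0$ independent of $p$. Thus $G_2f_n$ converges on $B(p,3c)$ to an $L_2$-solution which equals $w$ where $|x|<1$. This solution is unique, so it depends linearly and boundedly on $w$.

Taking $w=G_1(\cdot,y)$ extends $K$ to $B(p,3c)\times\{|y|>3/2\}$. The restrictions to the balls $B(p,c)$ are compatible by unique continuation. The second extension is obtained by symmetry.

{\em Step 2.} Let $\rho$ be the distance for the metric \eqref{eq:metric} with $b=(1+c/2)^{-2}$, and put
\[
\rho^*(x,y)=\rho(x/|x|^2,y/|y|^2),\qquad N_r=\{(x,y):1/4<|x|,|y|<4,\ \rho^*>r\}.
\]
Let $Z$ be the set where at least one of $|x|$, $|y|$ lies outside $(1/2,2)$. If $\rho^*>2$, then one of $|x|$, $|y|$ is less than $1+c/2$. Hence $K$ is already defined near $Z\cap N_2$. {\em We claim that there is a double solution on $N_3$ which equals $K$ on $Z\cap N_3$.}

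Every component of $N_r$ meets the interior of $Z$, as we see by moving $y$ away from $x$ along a geodesic. Thus an extension to $N_r$ is unique if it exists. It exists for large $r$, since then $N_r\subset Z$. Let $r_*\geq3$ be the least value for which it exists, and suppose that $r_*>3$. We will extend it across each point $(x_0,y_0)$ of the compact set where $\rho^*=r_*$ and $1/2\leq|x|,|y|\leq2$.

If the point is in $Z$, the original $K$ provides the local extension. Indeed, one variable may be moved so as to increase $\rho^*$ while staying in $Z$. Hence the two functions agree on open subsets of $N_{r_*}$ arbitrarily close to the point.

Otherwise, let $\Sigma$ be a small hypersurface formed by the geodesics which are orthogonal, at its midpoint, to the geodesic from $x_0$ to $y_0$. Here geodesics and distances refer to the conformally flat metric which defines $\rho^*$. Let $\psi_1$ and $\psi_2$ be the distance to $\Sigma$ minus $r_*/2$, near $x_0$ and $y_0$ respectively. The curvature is negative and the second fundamental form of $\Sigma$ vanishes at the midpoint. Thus these functions are smooth, and by the second variation formula their Hessians at $x_0$ and $y_0$ are positive definite on the orthogonal complement of the gradient. The Hessians vanish along the gradient, so $\psi_1$ and $\psi_2$ are Carleman weights.

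For $(x,y)$ near $(x_0,y_0)$, the geodesic from $x$ to $y$ crosses $\Sigma$, and so $\rho^*-r_*\geq\psi_1(x)+\psi_2(y)$. Lemma \ref{lm:hartogs} gives the local extension.

After shrinking their domains, the local extensions across the smooth hypersurface $\rho^*=r_*$ agree on overlaps by unique continuation. They give an extension to $N_r$ for some $r<r_*$. This contradiction proves the claim.

{\em Step 3.} Let $R=1+c/4$ and let $s\to\infty$ in \eqref{eq:metric}. For $x\in D$ the ball $\{y:\rho^*(x,y)\leq3\}$ shrinks to $x$, uniformly in $x$. Its complement in $\{1/4<|y|<4\}$ is connected, and all the extensions agree for $|y|>2$. Hence they agree with each other, and with $G_1$ when $|x|<1$.
\end{proof}

\section{Diagonal Estimate}\label{sec:diag}

Theorem \ref{th:mixed} gives no bound for $K$ near the diagonal. We supply one in this section, which makes no reference to elasticity.

\begin{theorem}\label{th:diag}
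Let $D\subset\R^d$ be open and connected. Let $\bK$ be a continuous vector valued function on $\{(x,y)\in D\times D:x\neq y\}$ which is almost harmonic in each variable, with a fixed constant. Suppose that $|\bK(x,y)|\lesssim|x-y|^{1-d}$ near one point of the diagonal. Then, locally uniformly for $x\in D$,
\begin{equation}\label{eq:expansion}
\bK(x,x+h)=\sum_{l=1}^d\mathbf{C}_l(x)\,\p_lE(h)+O(|h|^{5/3-d}),\qquad h\to0,
\end{equation}
with continuous coefficients $\mathbf{C}_l$.
\end{theorem}

The set of points near which $|\bK|\lesssim|x-y|^{1-d}$ is open, and \eqref{eq:expansion} holds there by Proposition \ref{prop:singular}. The coefficients are continuous because they are obtained from the locally uniform limit of $r^{d-1}\bK(x,x+rh)$. Thus it suffices to show that if this set contains a ball whose closure lies in $D$, then it contains the closure.

Our hypotheses are preserved, locally, by a Kelvin transform in both variables. We may therefore assume for the rest of this section that
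\[
D=\{1-4a<|x|^2<1+4a\},\qquad 0<a<1/8,
\]
and that the bound holds near each point with $|x|>1$. We must prove it near the unit sphere. Fix a small $r_0$ and define
\[
M(b,r)=1+\sup\{|\bK(x,y)|:\ b\leq|x|^2\leq1+3a,\ r\leq|x-y|\leq r_0\}.
\]

The main step is the following lemma. Its proof uses a form of the Pestov identity, for which see \cite{PSU}. A related estimate on shrinking spheres, for smooth scalar equations, appears in \cite{OAI2}.

\begin{lemma}\label{lm:energy}
If $1-2a\leq b\leq1$, $0<\delta\leq a$ and $s$ is large, then
\[
M(b+\delta,4e^{-s\delta})\leq e^{Cs}M(b,s^{-4}).
\]
Neither $C$ nor the lower bound for $s$ depends on $b$ or $\delta$.
\end{lemma}

\begin{proof}
We use the metric \eqref{eq:metric} and work in the region
\[
\rho(x,y)>1,\qquad |x-y|<3s^{-3},\qquad |x|^2<1+2a .
\]
We abbreviate $\ell=\ell(x)$. Along the geodesic from $x$ to $y$, the function $\ell$ changes by a factor $1+O(s^{-2})$. Hence $\ell\rho=|x-y|(1+O(s^{-2}))$. In particular $\ell\lesssim s^{-3}$, so a neighborhood of the region of width $s^{-3}$ lies in $|x|^2>b$. The quantity $t=\ell(\rho-1)\lesssim s^{-3}$ is comparable to the Euclidean distance to $\{\rho\leq1\}$.

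{\em Smoothing.} Cover the region by products of balls whose radii are a small fixed multiple of $t$, with bounded overlap, and take an associated Whitney partition of unity $\chi_i$. Let $H_i$ be the Poisson integral of $\bK$, in both variables, on the double of the $i$th product. By \eqref{eq:poisson}, $|\bK-H_i|\lesssim t\sup|\bK|$ there. The differences $H_i-H_j$ are harmonic, so their derivatives of order $k$ are $O(t^{1-k}\sup|\bK|)$ on the overlaps. Put
\[
v_0=(\ell(x)\ell(y))^{(d-2)/2}\,\bK,\qquad v=(\ell(x)\ell(y))^{(d-2)/2}\sum_i\chi_iH_i .
\]
Let $v^\sharp$ be the quadratic mean of $v_0$ on the ball about $(x,y)$ of radius $ct$. Here $c$ is small, and the products above are chosen much smaller than these balls.

For the rest of the proof, gradients, Laplacians and volumes refer to $g$. The scalar curvature is $O(s^2\ell^2)$, and $s^2\lesssim 1/t$. Thus the covariance of the conformal Laplacian gives
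\begin{equation}\label{eq:smooth}
|v-v_0|\lesssim t\,v^\sharp,\qquad|\nabla v|\lesssim\frac{v^\sharp}{\rho-1},\qquad|\Delta_xv|+|\Delta_yv|\lesssim\frac{\ell\,v^\sharp}{\rho-1}.
\end{equation}

{\em Geometry.} Along our geodesics the sectional curvatures are at most $-s\ell^2$, while $|R|\lesssim s^2\ell^2$ and $|\nabla R|\lesssim s^3\ell^3$. The Jacobi fields in \eqref{eq:index} are linear up to a relative error $O(\rho^2\sup|R|)$, so
\[
\Delta_y\rho=\frac{d-1}{\rho}-\int_0^\rho(\sigma/\rho)^2\,{\rm Ric}(\gamma',\gamma')\,d\sigma+O(s^4\ell^4\rho^3).
\]
The formula for $\Delta_x\rho$ is the same with $\gamma$ reversed. Write $\Box=\Delta_x-\Delta_y$. Since $\ell\rho\lesssim s^{-3}$, these formulas and \eqref{eq:index} give
\begin{equation}\label{eq:geometry}
|\Box\rho|\lesssim s^3\ell^3\rho^2\lesssim\ell^2\rho,\qquad \Hess\rho(\Xi,\Xi)\gtrsim s\,\ell^2\rho\,(|\Xi_1^\perp|^2+|\Xi_2^\perp|^2).
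\end{equation}
We also have $0\leq\Hess_y\rho\leq2/\rho$.

{\em Three integrals.} Let $Y=(\nabla_x\rho,-\nabla_y\rho)$, so that $Y\rho=0$. Let $\p_\nu v=\langle\nabla_y\rho,\nabla_yv\rangle$, and let $\nabla^\perp v$ consist of the components of $\nabla_xv$ and $\nabla_yv$ normal to $\gamma$. Then
\begin{equation}\label{eq:split}
|\nabla v|\lesssim|\nabla^\perp v|+|Yv|+|\p_\nu v| .
\end{equation}
Let $\chi$ be a cutoff which is one where $|x-y|\leq s^{-3}$ and $|x|^2\leq1+a$, and which vanishes where $|x-y|\geq2s^{-3}$ or $|x|^2\geq1+3a/2$. Put $N=4d$ and $d\omega=\chi\,\ell^2\rho\,(\rho-1)^N\,dV$ on $\rho>1$. Define
\[
I_0=\int\frac{(v^\sharp)^2}{(\rho-1)^2}\,d\omega,\qquad I_1=\int|\nabla v|^2d\omega,\qquad I_2=\int(|\nabla^\perp v|^2+|Yv|^2)\,d\omega .
\]
For fixed $s$ the function $\bK$ is bounded in our region. Thus these integrals are finite, and the integrations by parts below produce no terms at $\rho=1$.

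Let $\cE=e^{Cs}M(b,s^{-4})^2$. Where $|x-y|\geq s^{-3}/2$ or $|x|^2\geq1+3a/4$, we have $(v^\sharp)^2\leq\cE$. In the second case this follows from the known bound for $|x|>1$ and from $|x-y|\geq e^{-Cs}$. Hence all terms containing a derivative of $\chi$ are $O(\cE)$. We claim that
\begin{equation}\label{eq:threeI}
I_0\lesssim I_1+\cE,\qquad I_1\lesssim I_2+s^{-3}I_0+\cE,\qquad sI_2\lesssim I_0+I_1+\cE .
\end{equation}

For the first inequality, note that $\div_y(\rho(\rho-1)^{N-1}\nabla_y\rho)\geq(N-1)\rho(\rho-1)^{N-2}$. We multiply by $\chi\ell^2|v|^2$ and integrate by parts in $y$. This gives the Hardy inequality $\int|v|^2(\rho-1)^{-2}d\omega\lesssim I_1+\cE$. By Fubini's theorem, $I_0\lesssim\int|v_0|^2(\rho-1)^{-2}d\omega+\cE$. By \eqref{eq:smooth}, replacing $v_0$ by $v$ costs $O(s^{-6}I_0)$, which we absorb.

For the second, we use the Rellich identity
\[
\div_y\big(\p_\nu v\,\nabla_yv-\tfrac12|\nabla_yv|^2\nabla_y\rho\big)=\p_\nu v\,\Delta_yv+\Hess_y\rho(\nabla_yv,\nabla_yv)-\tfrac12|\nabla_yv|^2\Delta_y\rho .
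\]
Here and below we sum over the components of $v$. Multiplying by $\chi\ell^2\rho(\rho-1)^{N+1}$, integrating and using \eqref{eq:smooth}, we find
\[
\frac{N+1}2\int|\p_\nu v|^2d\omega\leq\frac{N+2}2I_2+(d+1)\int|\nabla_yv|^2d\omega+Cs^{-3}(I_0+I_1)+C\cE .
\]
Since $(N+1)/2>d+1$, the second inequality follows from \eqref{eq:split}.

For the third, put $\Xi=(\nabla_xv,-\nabla_yv)$ and $q=|\nabla_xv|^2-|\nabla_yv|^2$. On the product manifold we have the identity
\[
\div\big((Yv)\,\Xi-\tfrac12qY\big)=Yv\,\Box v+\Hess\rho(\Xi,\Xi)-\tfrac12q\,\Box\rho .
\]
The vector field on the left, applied to $\rho$, gives $|Yv|^2$. We multiply by $\chi(\rho-1)^N$ and integrate to obtain
\begin{multline*}
\int\chi(\rho-1)^N\Big(\frac{N|Yv|^2}{\rho-1}+\Hess\rho(\Xi,\Xi)\Big)dV\\
\leq\int\chi(\rho-1)^N\big(|Yv||\Box v|+|\Box\rho||\nabla v|^2\big)\,dV+C\cE .
\end{multline*}
By \eqref{eq:smooth},
\[
|Yv||\Box v|\leq\frac{|Yv|^2}{\rho-1}+C\ell^2\rho\,\frac{(v^\sharp)^2}{(\rho-1)^2}.
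\]
Since $(\rho-1)^{-1}\geq s\ell^2\rho$, the third inequality follows from \eqref{eq:geometry}.

{\em Conclusion.} For large $s$, \eqref{eq:threeI} gives $I_0\lesssim\cE$. Consider a point in the supremum which defines $M(b+\delta,4e^{-s\delta})$. If $|x-y|\geq s^{-4}$ or $|x|^2\geq1+a/2$, the desired bound is already known. Otherwise $\rho\geq3$ and $\chi=1$ near the point. The local sup estimate then gives $|\bK(x,y)|^2\leq e^{Cs}I_0$.
\end{proof}

\begin{proposition}\label{prop:poly}
We have $M(1-a,r)\leq r^{-C}$ for small $r$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma(r)=\log(4/r)$. Lemma \ref{lm:energy} with $s=\sigma^2$ and $\delta=1/\sigma$ gives
\[
\log M(b+1/\sigma,r)\leq C\sigma^2+\log M(b,\sigma^{-8}).
\]
Fix $r_*$ so small that this is valid for $r\leq r_*$, that $\sigma(\sigma^{-8})\leq\sigma/2$ for these $r$, and that $\sigma(r_*)\geq4/a$. Starting from $M(1-3a/2,r)$, we iterate until the radius exceeds $r_*$. The values of $\sigma$ decrease geometrically, and the total decrease in $b$ is at most $a/2$. Since $M(1-2a,r_*)$ is finite, we get $\log M(1-3a/2,r)\lesssim\sigma(r)^2$.

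We now apply the lemma once more, with $\delta=a/2$ and $s=2\sigma(r)/a$. This gives $\log M(1-a,r)\lesssim s+(\log s)^2\lesssim\sigma(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:diag}]
By Proposition \ref{prop:poly}, there is an integer $n\geq d-1$ with
\begin{equation}\label{eq:induct}
|\bK(x,x+h)|\lesssim|h|^{-n-1/3},\qquad1-a\leq|x|^2\leq1+3a,\quad |h|\leq r_0.
\end{equation}
Proposition \ref{prop:singular} gives $\bK(x,x+h)=\bK_0(x,h)+O(|h|^{2/3-n})$ with $\bK_0(x,h)=p(x,\p_h)E(h)$. Here $p(x,\cdot)$ is a harmonic polynomial, homogeneous of degree $k=n-d+2$, and it depends continuously on $x$. If $n=d-1$, we are done. If $n\geq d$, we will show that $p=0$. Then \eqref{eq:induct} holds with $n-1$ in place of $n$, and the theorem follows by induction. Note that for $n\geq d$ we already have $p=0$ when $|x|>1$.

Let $\varphi$ and $q$ be test functions, with $q$ supported away from the origin. The Euclidean operator $\Delta_x-\Delta_y$ maps $\varphi(x)q((y-x)/r)$ to $q\Delta\varphi-2r^{-1}\nabla\varphi\cdot\nabla q$. We pair this with $\bK$, use \eqref{eq:almost} in each variable, multiply by $r^{n+1-d}$ and let $r\to0$. The result is
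\begin{equation}\label{eq:limit}
\Big|\iint\bK_0\,\nabla\varphi\cdot\nabla q\,dx\,dh\Big|\lesssim\iint|\bK_0||\varphi||\nabla q|\,dx\,dh .
\end{equation}

Let $\mathcal V$ be the compact set of $\zeta\in\mathbb C^d$ whose real and imaginary parts are orthonormal. Take $q=\Delta(\eta(h)(\zeta\cdot h)^{k+1})$, where $\zeta\in\mathcal V$ and the cutoff $\eta$ is one near $0$. This function vanishes near $0$, and for every homogeneous polynomial $Q$ of degree $k+1$,
\[
\int q\,Q(\p)E\,dh=(-1)^k(k+1)!\,Q(\zeta).
\]
A homogeneous polynomial which vanishes on $\mathcal V$ is divisible by $\zeta\cdot\zeta$. Thus the norm $\|\cdot\|$ of $L^2(\mathcal V)$ is a norm on the harmonic polynomials of degree $k$. Integrating by parts in $h$ in \eqref{eq:limit}, we find that the distribution $\zeta\cdot\nabla_xp(x,\zeta)$ is a function, and that
\begin{equation}\label{eq:transport}
|\zeta\cdot\nabla_xp(x,\zeta)|\lesssim\|p(x,\cdot)\|,\qquad\zeta\in\mathcal V .
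\end{equation}

The operator $Z=\zeta\cdot\nabla-2\tau\zeta\cdot x$ satisfies $Z^*Z-ZZ^*=8\tau$. Hence
\[
8\tau\int e^{2\tau|x|^2}|f|^2\,dx\leq\int e^{2\tau|x|^2}|\zeta\cdot\nabla f|^2\,dx
\]
for compactly supported $f$ with $f$ and $\zeta\cdot\nabla f$ in $L^2$. We apply this to $f=\chi\,p(\cdot,\zeta)$, where $\chi$ is zero near $\{|x|^2\leq1-a\}$ and one for $|x|^2\geq1-a+\epsilon$. Integrating over $\mathcal V$ and using \eqref{eq:transport}, we obtain for large $\tau$
\[
\int e^{2\tau|x|^2}\chi^2\|p\|^2dx\leq C_\epsilon e^{2\tau(1-a+\epsilon)} .
\]
Letting $\tau\to\infty$ and then $\epsilon\to0$ gives $p=0$.
\end{proof}

\section{Boundary data, bilinear forms and Green operators}\label{sec:forms}

In this section we attach a common piece of material to $\Gamma$ and turn the boundary data into interior data. For the extended coefficients to be admissible, $\mu_1$ and $\mu_2$ must agree to first order on $\Gamma$. We prove this with oscillating boundary data, in the manner of Kohn and Vogelius \cite{KV}. Our test fields are nearly divergence free, so that no information about $\lambda$ is required.

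\begin{lemma}\label{lm:boundary}
If $\Lambda_1=\Lambda_2$, then $\mu_1=\mu_2$ and $\nabla\mu_1=\nabla\mu_2$ on $\Gamma$.
\end{lemma}

\begin{proof}
We extend the forms bilinearly to complex functions. Let $(x',t)$ be boundary normal coordinates near a point of $\Gamma$, with $t>0$ in $\Omega$. Let $k(x')$ be the value of $|\nabla x_1'|$ at $t=0$. The phase $\Phi=ix_1'-tk(x')$ satisfies $\nabla\Phi\cdot\nabla\Phi=O(t)$. For a real cutoff $\varphi$ supported in this chart, put $z=\tau^{-3/2}\varphi e^{\tau\Phi}$. Then
\begin{gather*}
\|\Delta z\|_{L^2(\Omega)}+\|t\nabla^2z\|_{L^2(\Omega)}\lesssim\tau^{-1},\\
|\nabla^2z|^2=\tau e^{-2\tau tk}\big(4k^4\varphi(x',0)^2+O(t+1/\tau)\big).
\end{gather*}
We use the boundary data $f=\nabla z$ if $m=1$, and $f=z$ if $m=2$. For $w'\in H^m_0(\Omega)$, two integrations by parts give
\[
\cB(f,w')=\int_\Omega(\lambda+2\mu)\Delta z\,\div u'+2\big(\Delta z\,\nabla\mu-(\nabla^2z)\nabla\mu\big)\cdot u'\,dx .
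\]
By Hardy's inequality this is $O(\tau^{-1}\|w'\|_{H^m})$. Thus $\|w_f-f\|_{H^m}\lesssim\tau^{-1}$, and
\[
\Lambda(f,\bar f)=\cB(f,\bar f)-\cB(w_f-f,\overline{w_f-f})=\int_\Omega2\mu|\nabla^2z|^2dx+O(\tau^{-2}).
\]
Hence $\int_\Omega(\mu_1-\mu_2)|\nabla^2z|^2dx=O(\tau^{-2})$. Letting $\tau\to\infty$ gives $\int_\Gamma k^3\varphi^2(\mu_1-\mu_2)=0$ for every $\varphi$, so $\mu_1=\mu_2$ on $\Gamma$. Knowing this, we multiply by $\tau$ before taking the limit, and we obtain $\int_\Gamma k^2\varphi^2\p_t(\mu_1-\mu_2)=0$.
\end{proof}

\begin{proposition}\label{prop:extend}
Suppose that $\Lambda_1=\Lambda_2$. Then the coefficients have admissible extensions to a bounded connected open set $\tilde\Omega\supset\Omega$ with the following property. There is a ball $B_0\Subset\tilde\Omega$ on which $\lambda_j=0$ and $\mu_j=1$, and the Green operators of $\tilde\Omega$ satisfy $G_1f=G_2f$ on $B_0$ for all $f\in L^2(B_0)$.
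\end{proposition}

\begin{proof}
Let $\cO'\Subset\cO$ be a small concentric ball. Put $\tilde\Omega=\Omega\cup\cO'$ and choose $B_0\Subset\cO'\setminus\bar\Omega$. Extend $\mu_1$ to a uniformly positive function in $W^{2,\infty}(\tilde\Omega)$ which is one on $B_0$. Outside $\Omega$, set $\mu_2=\mu_1$ and $\lambda_1=\lambda_2=0$. By Lemma \ref{lm:boundary}, both pairs are admissible.

Let $w_1=G_1f$. Define $w_2$ to be $w_1$ outside $\Omega$, and in $\Omega$ to be the $L_2$-solution with $w_2-w_1\in H^m_0(\Omega)$. Then $w_2\in H^m_0(\tilde\Omega)$. Let $\chi\in C_0^\infty(\cO)$ be one near $\bar\cO'$. Multiplication by $1-\chi$ maps $H^m_0(\tilde\Omega)$ into $H^m_0(\Omega)$. Thus for $\varphi\in C_0^\infty(\tilde\Omega)$, the integral over $\Omega$ in $\cB_j(w_j,\varphi)$ equals $\Lambda_j(\chi w_1,\chi\varphi)$, where $\Lambda_j$ is extended by continuity in $H^m$. It follows that $\cB_2(w_2,\varphi)=\cB_1(w_1,\varphi)$, and so $w_2=G_2f$.
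\end{proof}

\section{Main Result}\label{sec:main}

We first combine Theorems \ref{th:mixed} and \ref{th:diag} to enlarge the set on which the two operators have the same solutions.

\begin{lemma}\label{lm:transfer}
Under the hypotheses of Theorem \ref{th:mixed}, suppose in addition that the coefficients of $L_1$ are constant on some ball in $\Omega$. Then every $L_1$-solution on an open subset of $D$ is an $L_2$-solution.
\end{lemma}

\begin{proof}
{\em The size of $K$.} In the ball where the coefficients are constant, $G_1$ differs by a smooth function from the Kelvin matrix if $m=1$, and from a multiple of the fundamental solution of $\Delta^2$ if $m=2$. In the lift of either fundamental solution, the component obtained by forming $P$ in both variables is a multiple of $\Delta E$, so it vanishes off the diagonal. The other components are $O(|x-y|^{1-d})$.

By Theorem \ref{th:diag}, the lift of $G_1$ satisfies this bound near every point of the diagonal in $\Omega$. Since $K=G_1$ for $|x|<1$, a second application of the theorem shows that the lift $\bK$ of $K$ satisfies \eqref{eq:expansion} in $D$.

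{\em The transfer operator.} Let $w$ be an $L_1$-solution near $x\in D$. Let $\eta$ be a cutoff with small support which is one near $x$. Then $L_1(\eta w)$ vanishes near $x$, and we define
\[
Tw(x)=\langle L_1(\eta w),K(x,\cdot)\rangle .
\]
Since $K(x,\cdot)$ is an $L_1$-solution, this is independent of $\eta$. We may keep $\eta$ fixed as $x$ varies slightly, and so $Tw$ is an $L_2$-solution. We will prove that $Tw=w$. This holds for $|x|<1$, where $K=G_1$.

Let $\mathcal R$ be the space of infinitesimal rigid motions if $m=1$, and of affine functions if $m=2$. Its elements solve both equations. Since $D$ is connected, unique continuation gives
\begin{equation}\label{eq:rigid}
Tw=w\ \text{ in }D,\qquad w\in\mathcal R .
\end{equation}

Fix $x\in D$. We claim that for small $r$ there is a constant $c_r$ with
\begin{equation}\label{eq:osc}
|K(x,y)-c_r|\lesssim r^{m-d+1/2},\qquad r<|x-y|<4r .
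\end{equation}

{\em The plate.} If $m=2$, then $\nabla_x\nabla_yK$ is a component of $\bK$, so it is $O(|x-y|^{1-d})$. We integrate in $x$ along rays from $y$ to get $|\nabla_yK|\lesssim|x-y|^{3/2-d}$. This gives \eqref{eq:osc}.

{\em The Lam\'e system.} If $m=1$, then $K$ itself is a component of $\bK$. Summing over repeated indices, we have
\[
K_{ij}(x,x+h)=C_{ijl}(x)\,\p_lE(h)+O(|h|^{5/3-d}),
\]
and it is enough to show that $C_{ijl}=0$. The divergences of $K$ in $x$ and in $y$ are bounded by a multiple of $|\bK|\lesssim|h|^{1-d}$. We test them against $\varphi(x)q((y-x)/r)$ and let $r\to0$. This gives
\begin{equation}\label{eq:divfree}
C_{ijl}\,\p_i\p_lE(h)=0,\qquad C_{ijl}\,\p_j\p_lE(h)=0,\qquad h\neq0 .
\end{equation}

Next let $A$ be an antisymmetric matrix and $w(y)=A(y-x)$. Take the cutoff $\eta(y)=\eta_0((y-x)/r)$ with $\eta_0$ radial. Then $\eta w$ is divergence free, so
\[
L_1(\eta w)=-\mu_1\Delta(\eta w)-2e(\eta w)\nabla\mu_1 .
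\]
By \eqref{eq:rigid} we have $Tw(x)=0$. Letting $r\to0$ in the definition of $T$ gives
\[
0=-\mu_1(x)\,C_{ijl}\int\Delta\big(\eta_0(h)(Ah)_j\big)\,\p_lE(h)\,dh=-\mu_1(x)\,C_{ijl}A_{jl}.
\]
Thus $C_{ijl}$ is symmetric in $j$ and $l$. The second equation in \eqref{eq:divfree} now gives $C_{ijl}=a_i\delta_{jl}$, and the first gives $a_i\p_i\p_jE=0$. Hence $a=0$, which proves \eqref{eq:osc}.

{\em Conclusion.} Let $w$ be any $L_1$-solution near $x$, and let $w_0\in\mathcal R$ be its Taylor polynomial of degree $m-1$ at $x$. The lift of $w$ is in $C^{3/4}$, so $|w-w_0|\lesssim r^{m-1/4}$ on $B(x,4r)$. The value of $T$ does not change if we subtract a constant from $K(x,\cdot)$. We take $\eta$ to be one on $B(x,2r)$ and supported in $B(x,3r)$. Then \eqref{eq:rigid}, \eqref{eq:osc} and \eqref{eq:cacc} give
\[
|Tw(x)-w(x)|=|T(w-w_0)(x)|\lesssim r^{d-2m}\,r^{m-d+1/2}\,r^{m-1/4}=r^{1/4}.
\]
Thus $w=Tw$, and $w$ is an $L_2$-solution.
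\end{proof}

We now prove uniqueness from interior data.

\begin{theorem}\label{th:unique}
Let $L_1$ and $L_2$ be operators of the same type, with admissible coefficients on a bounded connected open set $\Omega$. Suppose that on some ball $B_0\Subset\Omega$ their coefficients are equal and constant, and that $G_1f=G_2f$ on $B_0$ for all $f\in L^2(B_0)$. Then $\lambda_1=\lambda_2$ and $\mu_1=\mu_2$ almost everywhere in $\Omega$.
\end{theorem}

\begin{proof}
Let $\Omega_0$ be the largest connected open set containing $B_0$ on which the coefficients agree almost everywhere. If $f\in L^2(B_0)$, then $G_1f-G_2f$ is a solution in $\Omega_0$ which vanishes on $B_0$, and so it vanishes on $\Omega_0$. By symmetry, $G_1f=G_2f$ on $B_0$ for all $f\in L^2(\Omega_0)$. Another use of unique continuation shows that this equality holds on $\Omega_0$.

Suppose that $\Omega_0\neq\Omega$. Choose a point of $\Omega_0$ close to a point of $\p\Omega_0\cap\Omega$, and take the largest ball about it which lies in $\Omega_0$. After a translation and a dilation, this ball is $B(0,1)$, its boundary meets $\p\Omega_0$, and $\bar B(0,4)\subset\Omega$.

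By Lemma \ref{lm:transfer}, there is a ball $B=B(0,R)$ with $R>1$ in which local $L_1$-solutions are $L_2$-solutions. Off the diagonal of $B\times B$, the kernel $G_1-G_2$ is therefore an $L_2$-solution in each variable. It vanishes on an open set, and so everywhere off the diagonal. The corresponding operator on $L^2(B)$ thus commutes with multiplication by the indicator functions of cubes, so it is a multiplication operator. It is also compact, and hence it is zero.

For $w\in C_0^\infty(B)$ we now have $G_1L_2w=G_2L_2w=w$ in $B$. Applying $L_1$ gives $L_1w=L_2w$.

Put $\nu=\mu_1-\mu_2$ and $\kappa=\lambda_1-\lambda_2+2\nu$. If $m=1$, we apply the last equality to gradients and take the divergence. For both values of $m$ we arrive at
\[
\Delta(\kappa\Delta z)+2\big(\nabla^2\nu-(\Delta\nu)I\big):\nabla^2z=0,\qquad z\in C_0^\infty(B).
\]
Take $z=\varphi e^{i\tau x_1}$ with $\varphi$ real, pair with $\tau^{-4}\bar z$ and let $\tau\to\infty$. This gives $\int\kappa\varphi^2\,dx=0$ for all $\varphi$, so $\kappa=0$ in $B$. Then $\nabla^2\nu=(\Delta\nu)I$, and taking the trace shows that $\nabla^2\nu=0$. Since $\nu=0$ on $B(0,1)$, we have $\nu=0$ on $B$. Thus $B\subset\Omega_0$, which is a contradiction.
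\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Theorem \ref{th:unique} to the extensions given by Proposition \ref{prop:extend}.
\end{proof}

\appendix
\section{Two facts about the Laplacian}

Both results in this appendix are standard, and we include proofs in the form we need. We rely on H\"ormander's Carleman estimate \cite[Chapter VIII]{Hor}. Write $\|z\|_{H^k_\tau}=\|(\tau^2-\Delta)^{k/2}z\|_{L^2}$. The estimate says that if $\psi$ is a Carleman weight on a compact set, then for large $\tau$ and all $v\in H^2$ supported in the set,
\begin{equation}\label{eq:hormander}
\|e^{\tau\psi}v\|_{H^2_\tau}\lesssim\tau^{1/2}\|e^{\tau\psi}\Delta v\|_{L^2}.
\end{equation}
We shift it by two derivatives, as in Salo and Tzou \cite{ST}.

\begin{proposition}\label{prop:shift}
For $v\in L^2$ supported in the same set and large $\tau$, we have $\|e^{\tau\psi}v\|_{L^2}\lesssim\tau^{1/2}\|e^{\tau\psi}\Delta v\|_{H^{-2}_\tau}$.
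\end{proposition}

\begin{proof}
We may assume that $\psi\in C_0^\infty(\R^d)$. Let $z=e^{\tau\psi}v$, $\Delta_\psi=e^{\tau\psi}\Delta e^{-\tau\psi}$ and $J=(\tau^2-\Delta)^{-1}$. Let $\chi$ be a cutoff which is one near the set and is supported where $\psi$ is a Carleman weight. By the semiclassical calculus, $\|(1-\chi)Jz\|_{H^2_\tau}$ and $\|[\Delta_\psi,\chi J]z\|_{L^2}$ are both $O(\tau^{-1}\|z\|_{L^2})$. Thus \eqref{eq:hormander}, applied to $e^{-\tau\psi}\chi Jz$, gives
\[
\|z\|_{L^2}=\|Jz\|_{H^2_\tau}\lesssim\tau^{1/2}\|J\Delta_\psi z\|_{L^2}+\tau^{-1/2}\|z\|_{L^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:singular}
Let $n\geq d-1$ be an integer. Suppose that $U$ is almost harmonic in $0<|h|<r_0$ and that $|U|\lesssim|h|^{-n-1/3}$. Then there is a harmonic polynomial $p$, homogeneous of degree $n-d+2$, with
\[
U(h)=p(\p)E(h)+O(|h|^{2/3-n}),\qquad|h|<r_0/2 .
\]
The implied constant depends only on $n$, $d$, $r_0$ and the constants in the hypotheses.
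\end{proposition}

\begin{proof}
Let $j=n-d+1$. Let $E_j(h,z)$ be $E(h-z)$ minus its Taylor polynomial of degree $j$ in $z$ at $z=0$. With $F$ and $F_0$ as in \eqref{eq:almost}, put
\[
V(h)=\int_{|z|<r_0}F(z)\cdot\nabla_zE_j(h,z)-F_0(z)E_j(h,z)\,dz .
\]
For $|z|<|h|/2$ we use $|E_j|+|\nabla_zE_j|\lesssim|z|^j|h|^{1-d-j}$. For $|z|>|h|/2$ we estimate $E(h-z)$ and each term of the Taylor polynomial separately. Since $j+d-1<n+1/3<j+d$, both parts are $O(|h|^{2/3-n})$.

The function $U-V$ is harmonic in the punctured ball and is $O(|h|^{-n-1/3})$. Its expansion in spherical harmonics therefore begins with a term which is homogeneous of degree $-n$, and such a term has the form $p(\p)E$. The remaining terms sum to $O(|h|^{2/3-n})$.
\end{proof}

\end{document}
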